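\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
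\newcommand{\cM}{\mathcal M}
\newcommand{\fP}{\mathfrak P}

\title[The Optimal Arithmetic Spectral Gap]{The Optimal Spectral Gap of Arithmetic Hyperbolic Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Closed hyperbolic surfaces of large area, arithmetic ones included, can have a spectral gap arbitrarily close to the bottom of the spectrum of the hyperbolic plane. In dimension $d$ the corresponding value is $(d-1)^2/4$. We prove that for large $d$ no arithmetic manifold comes near this value, and we determine the true optimum: the largest first eigenvalue of a closed arithmetic hyperbolic $d$-manifold is exactly $d-2$ if $d$ is even, and exactly $2d-6$ if $d$ is odd. The upper bound is uniform over all commensurability classes. It comes from totally geodesic subspaces of very small relative volume, which we find using Siegel's mean value formula. For the lower bound we construct, in every odd dimension $d\ge7$, a tower of closed manifolds with $\lambda_1\ge 2d-6$, which improves on the bound $d-2$ of Bergeron and Clozel. We also show that \emph{every} closed quaternionic hyperbolic manifold of large even quaternionic dimension $m$ has $\lambda_1<16m$, although the spectrum of its universal cover starts at $(2m+1)^2$.
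\end{abstract}

\maketitle

\section{Introduction}

Colin de Verdi\`ere \cite{CdV} showed that finitely many Laplace eigenvalues of a closed manifold can be prescribed by a suitable choice of metric. Mukherjee \cite{Muk} recently proved an approximate version for metrics of constant curvature $\kappa<0$. In dimensions $d\ge3$ his manifolds are arithmetic, and $|\kappa|\to\infty$ along the approximation. He also observed that $\lambda_1/|\kappa|$ is bounded in terms of $d$, so that not every target can be reached at $\kappa=-1$. The first question in the inverse problem at fixed curvature is therefore how large $\lambda_1$ can be.

There is a natural guess. The spectrum of $\HH^d$ is $[(d-1)^2/4,\infty)$, and by Cheng's theorem \cite{Cheng} we have $\limsup\lambda_1\le (d-1)^2/4$ along any sequence of closed hyperbolic $d$-manifolds whose volumes diverge. For $d=2$ this bound is sharp by a theorem of Hide and Magee \cite{HM}, and it remains sharp among arithmetic surfaces \cite{LM,HP}. Magee and Thomas \cite{MT} conjectured sharpness for $d=3$; see also \cite{HPRT}. In higher dimensions, Bergeron and Clozel \cite{BC} proved that congruence manifolds attached to orthogonal groups satisfy $\lambda_1\ge d-2$. This leaves a gap between a linear lower bound and a quadratic upper bound.

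We close this gap for arithmetic manifolds of large dimension. The answer is linear in $d$ and depends on the parity of $d$. Put
\[
\Lambda_d:=\begin{cases} d-2,& d\text{ even},\\ 2d-6,& d\text{ odd}.\end{cases}
\]

\begin{theorem}[Optimal Arithmetic Spectral Gap]\label{thm:main}
There is an absolute constant $d_0$ such that the following hold.
\begin{enumerate}
\item \emph{Unavoidable eigenvalues:} if $d\ge d_0$, every closed arithmetic hyperbolic $d$-manifold or orbifold has $d-2$ or $2d-6$ as an eigenvalue. If it is defined by a quadratic form, as is always the case for even $d$, then $d-2$ is an eigenvalue.
\item \emph{Large gaps:} for every odd $d\ge7$ there is a tower of closed arithmetic hyperbolic $d$-manifolds with injectivity radius tending to infinity and $\lambda_1\ge 2d-6$.
\end{enumerate}
Moreover, for $d\ge d_0$,
\[
\max\{\lambda_1(M): M\text{ a closed arithmetic hyperbolic $d$-manifold}\}=\Lambda_d,
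\]
and the maximum is attained by manifolds of arbitrarily large injectivity radius.
\end{theorem}

\begin{corollary}[Obstructions to spectral prescription]\label{cor:inverse}
Let $d\ge d_0$. Suppose that $0<\lambda_1^*\le\dots\le\lambda_k^*$ can be approximated arbitrarily well by the first $k$ positive eigenvalues of closed arithmetic $d$-manifolds of curvature $-1$. Then $\lambda_1^*\le\Lambda_d$, and this bound is optimal. If $d$ is even and $\lambda_k^*\ge d-2$, then $d-2$ occurs in the list.
\end{corollary}

The method also applies to quaternionic hyperbolic space $\HH^m_{\mathbf H}$, with curvature normalized to lie in $[-4,-1]$. There all lattices are arithmetic, so the conclusion concerns all closed manifolds.

\begin{theorem}[Quaternionic Hyperbolic Manifolds]\label{thm:quat}
There is an absolute constant $C$ such that, for all sufficiently large even $m$, every closed manifold covered by $\HH^m_{\mathbf H}$ satisfies $\lambda_1\le 16m-8+Ce^{-m/C}$.
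\end{theorem}

The spectrum of $\HH^m_{\mathbf H}$ starts at $(2m+1)^2$. Hence the analogue of the Hide--Magee theorem is false for these negatively curved symmetric spaces.

\begin{remark}[Non-arithmetic manifolds]
The non-arithmetic manifolds of \cite{GPS,BT} are glued along embedded totally geodesic hypersurfaces. Proposition~\ref{prop:embedded} shows that every closed hyperbolic $d$-manifold containing such a hypersurface has $\lambda_1\le d-2+o(1)$ as $d\to\infty$. We prove nothing about non-arithmetic manifolds without one.
\end{remark}

\begin{remark}[The constant $d_0$]
The constant $d_0$ is effective, but we have not computed it. Section~\ref{sec:example} treats an explicit family in which the eigenvalue $d-2$ is present for every $d\ge15$.
\end{remark}

\emph{Notation.} The space $\X$ is $\HH^d$ or $\HH^m_{\mathbf H}$, and $\Delta\ge0$ is its Laplacian. Lattices in $\operatorname{Isom}(\X)$ are cocompact and may have torsion. We write $\lambda_1(\Gamma)$ for the least positive eigenvalue on $\Gamma\backslash\X$. The \emph{density} of a $\Gamma$-invariant subset of $\X$ is the proportion of $\Vol(\Gamma\backslash\X)$ that it occupies; this does not change on passing to a subgroup of finite index. The letter $C$ denotes absolute constants, which may vary from line to line.

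\subsection*{Strategy and relation to prior work}

A tube around a totally geodesic subspace of codimension $c\in\{1,2\}$ in $\HH^d$ carries a function with Rayleigh quotient close to $c(d-1-c)$. If the tubes around a $\Gamma$-invariant family of such subspaces have small density, this bounds $\lambda_1(\Gamma)$. The problem is to find a sparse family without any information on the number field, the form or the level. We reduce this to an estimate for a product of local densities. At each real place we gain the volume of a Euclidean ball, which is of order $d^{-d/2}$, and we show that all other factors together cost only $C^d$ per real place. One loss, caused by isometries of Atkin--Lehner type, is not absorbed in this way. We remove it by a linear independence argument.

The closest earlier work is the following.
\begin{itemize}
\item Burger, Li and Sarnak \cite{BLS} discovered that totally geodesic subspaces produce the eigenvalues $c(d-1-c)$ on suitable congruence covers, and Lemma~\ref{lem:tube} is a quantitative form of their mechanism. Their result requires the level to be deep, so it does not prevent other arithmetic manifolds from having a large gap. Our task is to treat all lattices, the maximal ones included.
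\item Bergeron and Clozel \cite{BC} proved that the low spectrum of congruence manifolds is quantized (Theorem~\ref{thm:BC}). We use this in the last step, to turn approximate bounds into exact ones.
\item Weighing local gains against class numbers is familiar from Borel and Prasad \cite{BP}. Lemma~\ref{lem:selmer} adapts an argument of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BST}, keeping track of the degree.
\item The lower bound uses the restriction method of Burger and Sarnak \cite{BS}, which we carry out while holding the level fixed at one prime. The idea that a division algebra at a finite place excludes non-tempered representations appears in the cohomology vanishing theorems of Clozel \cite{Clo}.
\end{itemize}

\subsection*{Organization}
Section~\ref{sec:tubes} contains the geometric estimates. Section~\ref{sec:local} describes the arithmetic groups and proves the local bounds. Section~\ref{sec:sparse} constructs a sparse family of subspaces, and Section~\ref{sec:upper} deduces the upper bound for every arithmetic lattice. Section~\ref{sec:odd} constructs the towers. The theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:example} contains the example.

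\section{Tubes Around Totally Geodesic Subspaces}\label{sec:tubes}

Let $P\subset\X$ be one of the totally geodesic subspaces in the table below. In terms of the distance $\rho$ to $P$, the volume element is proportional to $J(\rho)=\sinh^{\alpha-1}\rho\,\cosh^\beta\rho$. Put $\lambda_*=\alpha(\beta-1)$.
\[
\begin{array}{c|c|c|c}
\text{type}&P\subset\X&(\alpha,\beta)&\lambda_*\\ \hline
\mathrm I&\HH^{d-1}\subset\HH^d&(1,\,d-1)&d-2\\
\mathrm{II}&\HH^{d-2}\subset\HH^d&(2,\,d-2)&2d-6\\
\mathrm Q&\HH^{m-1}_{\mathbf H}\subset\HH^m_{\mathbf H}&(4,\,4m-1)&16m-8
\end{array}
\]
The \emph{tube} around $P$ is its closed $\frac12$-neighborhood. We assume $\beta\ge2$.

\begin{lemma}[Sparse tubes bound the gap]\label{lem:tube}
Let $\mathcal P$ be a nonempty, locally finite family of subspaces of one of these types, invariant under a lattice $\Gamma$. If the union of their tubes has density at most $\eta<1$, then
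\[
\lambda_1(\Gamma)\le\frac{\lambda_{\mathrm{tube}}}{1-\eta},\qquad \lambda_{\mathrm{tube}}\le\lambda_*+Ce^{-\beta/C},
\]
where $\lambda_{\mathrm{tube}}$ is the least eigenvalue of $-J^{-1}(Ju')'$ on $[0,\frac12]$ with $u'(0)=u(\frac12)=0$.
\end{lemma}

\begin{proof}
Let $u\ge0$ be the first eigenfunction, extended by zero. Since $u'(\frac12)\le0$, the function $u_P=u(\dist(\cdot,P))$ satisfies $\Delta u_P\le\lambda_{\mathrm{tube}}u_P$ as a distribution. The same holds for the nonzero, nonnegative, $\Gamma$-invariant Lipschitz function $f=\sum_{P\in\mathcal P}u_P$. Thus $\int|\nabla f|^2\le\lambda_{\mathrm{tube}}\int f^2$, where we integrate against the probability measure on $\Gamma\backslash\X$. By Cauchy--Schwarz, $(\int f)^2\le\eta\int f^2$. The test function $f-\int f$ gives the first inequality.

The function $u_0=\cosh^{1-\beta}\rho$ satisfies $Ju_0'=(1-\beta)\sinh^\alpha\rho$, and hence $-(Ju_0')'=\lambda_*Ju_0$. Testing with $\chi u_0$, where $\chi(\frac12)=0$, and integrating by parts gives
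\begin{equation}\label{eq:groundstate}
\lambda_{\mathrm{tube}}\le\lambda_*+
\frac{\int_0^{1/2}\chi'^2\,\sinh^{\alpha-1}\rho\,\cosh^{2-\beta}\rho\,d\rho}
{\int_0^{1/2}\chi^2\,\sinh^{\alpha-1}\rho\,\cosh^{2-\beta}\rho\,d\rho}.
\end{equation}
Take $\chi=1$ on $[0,\frac14]$ and linear on $[\frac14,\frac12]$. The numerator is at most $C\cosh^{2-\beta}(\frac14)$, and the denominator is at least $C^{-1}\cosh^{2-\beta}(\frac18)$.
\end{proof}

Our first application needs no arithmetic. The shadows in the proof are those of Basmajian \cite{Bas}; for volume bounds of this kind see also Miyamoto \cite{Miy}.

\begin{proposition}\label{prop:embedded}
For large $d$, a closed hyperbolic $d$-manifold $M$ containing a closed embedded totally geodesic hypersurface satisfies $\lambda_1(M)\le d-2+Ce^{-d/C}$.
\end{proposition}

\begin{proof}
Cut $M$ along the hypersurface to obtain $M'$. The universal cover of each component of $M'$ is the complement in $\HH^d$ of a family of open half-spaces at positive distance from each other. Define $\rho_0=\frac12\log3>\frac12$, so that $\tanh\rho_0=\frac12$.

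Let $P,P'$ be boundary hyperplanes at distance $\ell$. Let $y\in P$ lie at distance $s$ from their common perpendicular. The inward normal ray at $y$ meets $P'$ exactly when $\cosh s<\coth\ell$, and it does so at the time $\rho$ given by $\tanh\rho=\tanh\ell\cosh s$. Call the ball $\{\cosh s<\coth\ell\}\subset P$ the shadow of $P'$. Distinct shadows in $P$ are disjoint, because a ray that enters a half-space stays in it. They are permuted freely by the stabilizer of $P$.

The rays that meet $P'$ by time $\rho_0$ start in the smaller ball $\{\cosh s\le\frac12\coth\ell\}$. A ball $\{\cosh s\le Z\}$ in $P$ has volume proportional to $\int_1^Z(z^2-1)^{(d-3)/2}dz$. So the smaller ball occupies at most $2^{2-d}$ of the shadow. Hence, on at least half of $\partial M'$, the normal segment of length $\rho_0$ stays in $M'$.

From a point at distance less than $\rho_0$ from a half-space, that half-space is seen as a spherical cap of radius greater than $\pi/3$. Three such caps cannot be disjoint. Thus the normal segments cover almost every point at most twice, and
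\[
2\Vol(M)\ge\tfrac12\Vol(\partial M')\int_0^{\rho_0}\cosh^{d-1}\rho\,d\rho .
\]
The $\frac12$-neighborhood of the hypersurface has volume at most $\Vol(\partial M')\int_0^{1/2}\cosh^{d-1}\rho\,d\rho$. Its density is therefore at most $Ce^{-d/C}$, and Lemma~\ref{lem:tube} applies.
\end{proof}

\section{Arithmetic Lattices and Local Estimates}\label{sec:local}

\subsection{The three types of forms}\label{sec:types}

Let $F$ be a totally real field of degree $r$, with discriminant $\mathsf d_F$ and ad\`ele ring $\A$. Real places are denoted by $\sigma$, and one of them, $\sigma_1$, is distinguished. Finite places are denoted by $v$, with valuation ring $\cO_v$, uniformizer $\pi$ and residue field of order $q=q_v$.

Let $D$ be either $F$ or a quaternion division algebra over $F$ with its standard involution. Let $h$ be a nondegenerate $\epsilon$-hermitian form on a right $D$-vector space $V$. Put
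\[
T=\{b\in D:\bar b=\epsilon b\},\qquad Q(x)=h(x,x)\in T .
\]
We consider three cases. In each we specify integers $c,n$ with $\dim_FV=cn$, a linear form $\tr$ on $D$, and a polynomial $N$ of degree $c$ on $T$:
\[
\begin{array}{c|c|c|c|c|c|c}
\text{type}&D&\epsilon&c&n&\tr&N(b)\\ \hline
\mathrm I&F&1&1&d+1&\mathrm{id}&b\\
\mathrm{II}&\text{split at every }\sigma&-1&2&d+1&\operatorname{trd}&\nrd b\\
\mathrm Q&\text{ramified at every }\sigma&1&1&4(m+1)&\frac12\operatorname{trd}&b
\end{array}
\]
Note that $\dim_FT\le3$, that $N(b)\ne0$ for $0\ne b\in T$, and that $d$ is odd in type II. \emph{In type Q we always assume that $m$ is even.}

At a place where $D$ becomes a matrix algebra, $V$ becomes $W\oplus W$ and
\begin{equation}\label{eq:morita}
h(x,y)=\pm\begin{pmatrix}0&1\\-1&0\end{pmatrix}\bigl(s(x_i,y_j)\bigr)_{i,j=1,2}.
\end{equation}
Here $s$ is a bilinear form on $W$, symmetric in type II and alternating in type Q. The similitudes of $h$ are then those of $s$. We call such places \emph{split}. In type I all places count as split, with $(W,s)=(V,h)$.

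We require that, at each real place, we can identify $V_\sigma=(\R^n)^c$ and $T_\sigma=\operatorname{Sym}_c(\R)$ so that $N=\det$ and $Q(x_1,\dots,x_c)$ is the Gram matrix of a standard form on $\R^n$. This form is Euclidean for $\sigma\ne\sigma_1$, and it is that of $\R^{d,1}$ or $\mathbf H^{m,1}$ for $\sigma=\sigma_1$. The negative lines in the latter space form $\X$. If $x\in V_{\sigma_1}$ and $Q(x)$ is positive definite, the negative lines orthogonal to $x_1,\dots,x_c$ form a subspace $P_x\subset\X$ of the corresponding type in Section~\ref{sec:tubes}.

Let $\mathrm U(h)$ be the isometry group of $h$, and let $G$ be the simply connected cover of its identity component $\mathrm U(h)^\circ$. For a field $k\supset F$, let $\bar G(k)$ be the group of similitudes of $h$ over $k$ modulo $k^\times$. The multiplier gives a homomorphism $\mu:\bar G(k)\to k^\times/k^{\times2}$. The group $\bar G(F)$ acts on $\X$ by isometries and on $G$ by conjugation.

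We use the standard classification of arithmetic lattices (see \cite{BBKS,EK}). For $d\ge8$, every arithmetic lattice in $\operatorname{Isom}(\HH^d)$ is conjugate to a subgroup $\Gamma<\bar G(F)$ commensurable with the image of the isometry group of an $\cO_F$-lattice in $V$, for data of type I or II. The same holds for $\HH^m_{\mathbf H}$ with data of type Q. The quotient is compact exactly when $h$ is anisotropic. Until the end of Section~\ref{sec:upper} we fix such a $\Gamma$, and we assume that $n$ exceeds a large absolute constant.

\subsection{Balanced lattices}

For $b\in T$, the polarization of the quadratic form $\tr(bQ(x))$ is
\[
B_b(x,y)=2\tr(b\,h(x,y)).
\]
At a split place $B_b=s\otimes b'$, where $b'$ is a form in one or two variables that depends linearly on $b$. Computing over a splitting field, we see that in any $F$-basis of $V$
\begin{equation}\label{eq:det}
\det B_b=a_0N(b)^n\qquad\text{for some }a_0\in F^\times.
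\end{equation}
An $\cO_v$-lattice $L_v\subset V_v$ is \emph{balanced} if, for every nonzero $b\in T_v$, the form $B_b$ has rank at least $n/4$ on $L_v/\pi L_v$ after it is rescaled so that $B_b(L_v,L_v)=\cO_v$.

\begin{lemma}\label{lem:balanced}
Let $K<\bar G(F_v)$ be compact. There is a balanced lattice $L_v$ whose homothety class is fixed by every element of $K$ whose multiplier has even valuation. At a split place, $L_v$ is $\cM$ (type I) or $\cM\oplus\cM$ for a lattice $\cM\subset W$.
\end{lemma}

\begin{proof}
At a split place put $E=F_v$. Otherwise put $(E,W,s)=(D_v,V_v,h)$. Let $\cO_E$ be the maximal order of $E$, with maximal ideal $\fP$. The elements in question are represented by similitudes with unit multiplier, and these representatives form a compact group $K^1$. Among the $K^1$-stable $\cO_E$-lattices in $W$ on which $s$ is integral, choose a maximal one $\cL$, with dual $\cL^\#$. Let $j\ge0$ be least with $\cL^\#\fP^j\subset\cL$. If $j\ge2$, then $\cL+\cL^\#\fP^{j-1}$ is stable, integral and larger than $\cL$. Hence $\cL\subset\cL^\#\subset\cL\fP^{-1}$.

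One of these two inclusions has a quotient of dimension at most $\frac12\dim_EW$ over $\cO_E/\fP$. Call it $\cM\subset\cM'$. Then $\cM'$ is $\cM^\#$ or $\cM^\#\fP^{-1}$, and
\[
\cM'\fP\subset\cM\subset\cM',\qquad \dim\cM/\cM'\fP\ge\tfrac12\dim_EW .
\]

In the split case, a multiple of $s$ is integral on $\cM$ and has rank at least $\frac12\dim W\ge n/4$ modulo $\pi$. Tensoring with a form $b'$ that is integral and nonzero modulo $\pi$ does not lower the rank.

In the other case take $L_v=\cM$. The dual of $\cM$ with respect to $B_b$ is $\cM'\fP^i$ for some $i$, because all fractional ideals of $\cO_E$ are powers of $\fP$. Suppose $B_b(\cM,\cM)=\cO_v$. Since $\fP^2=\pi\cO_E$, the radical of $B_b$ modulo $\pi$ is the image of $\cM\cap\cM'\fP^{i+2}$. It is a proper subspace, so $i+2\ge1$. It therefore lies in the image of $\cM'\fP$. As $\cO_E/\fP$ has $q^2$ elements, its codimension is at least $\dim_DV\ge n/4$.
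\end{proof}

For each $v$ choose a compact open subgroup $K_v<\bar G(F_v)$ containing $\Gamma$, and a lattice $L_v$ as in the lemma. Call $v$ \emph{good} if $v\nmid2$, $v$ is split, and $\cM$ is unimodular for a multiple of $s$. Let $\Sigma$ be the set of the remaining finite places. Since $\Gamma$ is finitely generated, at almost all $v$ we may take for $L_v$ the completion of one fixed $\cO_F$-lattice, and for $K_v$ the stabilizer of its homothety class. Then $\Sigma$ is finite, and the $L_v$ are the completions of a lattice $L\subset V$.

\subsection{Local densities}

Let $\psi$ be the standard character of $\A/F$. The self-dual measure on $F_v$ gives $\cO_v$ a volume $\omega_v\le1$, and $\prod_v\omega_v=\mathsf d_F^{-1/2}$. At every place we give $T$ the measure $dt$ that is self-dual for $\psi(\tr(bt))$. We give $V$ the measure $dx$ equal to $|a_0|^{1/2}$ times the product measure in the basis used in \eqref{eq:det}. Thus
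\begin{equation}\label{eq:selfdual}
|N(b)|^{n/2}dx\ \text{ is self-dual for }\psi\circ B_b\ \text{ whenever }N(b)\ne0 .
\end{equation}
At a real place $dx$ is $2^{cn/2}$ times Lebesgue measure. By the product formula, the resulting adelic measures are the Tamagawa measures.

Over the set $N(t)\ne0$ the map $Q$ is a submersion. We write $\theta_t=dx/dt$ for the quotient measure on the fiber $X_t=Q^{-1}(t)$.

Define a lattice in $T_v$, its norm, and a number, by
\[
\cB_v=\{b:\psi_v(B_b(L_v,L_v))=1\},\quad
\|b\|_v=\min\{|a|_v:b\in a\cB_v\},\quad
\nu_v=\max_{b\in\cB_v}|N(b)|_v .
\]
The $\cB_v$ are the completions of a lattice in $T$, and $\nu_v=1$ for almost all $v$. Let $\mathfrak g_v(b)$ be the average of $\psi_v(\tr(bQ(x)))$ over $x\in L_v$.

\begin{lemma}[Gauss sums and densities]\label{lem:density}
We have $|\mathfrak g_v(b)|\le\max(1,\|b\|_v)^{-n/8}$. If $N(t)\neq0$, then
\begin{equation}\label{eq:local}
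\theta_t(L_v)\le(1-q^{-2})^{-1}\,\omega_v\,\nu_v^{-(n-c-1)/2}.
\end{equation}
If $v\in\Sigma$ and $v\nmid2$, the right side may be multiplied by $q^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: Fourier inversion.} Let $R=\{z\in L_v:\psi_v(B_b(z,L_v))=1\}$. Expanding the square gives $|\mathfrak g_v(b)|^2\le[L_v:R]^{-1}$. If $\|b\|_v=q^j$ with $j\ge1$, then $[L_v:R]\ge q^{jn/4}$ by elementary divisors, because $L_v$ is balanced. This proves the first claim.

The function $t\mapsto\theta_t(L_v)$ is a density for the image under $Q$ of $dx|_{L_v}$, and it is continuous where $N(t)\ne0$. Fourier inversion gives, for $n\ge40$,
\[
\theta_t(L_v)\le\Vol(L_v)\int_{T_v}|\mathfrak g_v|
\le\Vol(L_v)\Vol(\cB_v)\sum_{j\ge0}q^{j(3-n/8)}
\le\frac{\Vol(L_v)\Vol(\cB_v)}{1-q^{-2}} .
\]

\emph{Step 2: The two volumes.} Choose $b_0\in\cB_v$ with $|N(b_0)|_v=\nu_v$. The annihilator $L_v^\perp$ of $L_v$ under $\psi_v\circ B_{b_0}$ contains $L_v$. By \eqref{eq:selfdual},
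\begin{equation}\label{eq:volL}
\Vol(L_v)=\nu_v^{-n/2}\,[L_v^\perp:L_v]^{-1/2}\le\nu_v^{-n/2}.
\end{equation}
If $(e_i)$ is a basis of $\cB_v$, then
\begin{equation}\label{eq:volB}
\Vol(\cB_v)=\omega_v^{\dim T}\,\bigl|\det\bigl(\tr(e_ie_j)\bigr)\bigr|_v^{1/2}\le\omega_v\,\nu_v^{(c+1)/2}.
\end{equation}
For $c=1$ this is immediate. For $c=2$ we have $\tr(bb')=N(b)+N(b')-N(b+b')$, so the ternary form $N(b_0)^{-1}\tr(bb')$ is integral on $\cB_v$. This proves \eqref{eq:local}.

\emph{Step 3: The gain.} Let $v\in\Sigma$ with $v\nmid 2$. If $v$ is split, then no multiple of $s$ is unimodular on $\cM$, so no multiple of $s\otimes b_0'$ is unimodular on $L_v$. Hence $L_v^\perp\ne L_v$, and \eqref{eq:volL} improves by $q^{-1/2}$.

Suppose that $v$ is not split. In odd residue characteristic, a quadratic space containing a unimodular lattice has an anisotropic kernel of dimension at most $2$. In type II the ternary form above is anisotropic, so \eqref{eq:volB} improves by $q^{-1/2}$. In type Q the space $(V_v,Q)$ is the sum of $m+1$ copies of the norm form of $D_v$. Since $m+1$ is odd, its anisotropic kernel has dimension $4$, and again $L_v^\perp\ne L_v$.
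\end{proof}

\section{A Sparse Family of Subspaces}\label{sec:sparse}

\subsection{A small positive value of the form}

The powers of $\nu_v$ in \eqref{eq:local} will cancel against the real places, provided that $t$ is small enough.

\begin{lemma}\label{lem:small}
There is $t\in T$, positive definite at every real place, such that $t\in Q(L_v)$ for all $v$ and
\[
\prod_\sigma|N(t)|_\sigma\le C^r\prod_v\nu_v .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A height sum.} Put $Y=2(\prod_v\nu_v)^{1/(cr)}$, and let $\|\cdot\|_\sigma$ be the operator norm on $T_\sigma=\operatorname{Sym}_c(\R)$. We have $|N(b)|_v\le\nu_v\|b\|_v^c$ and $|N(b)|_\sigma\le\|b\|_\sigma^c$. For $0\ne b\in T$ the product formula therefore gives
\begin{equation}\label{eq:product}
\prod_v\|b\|_v\prod_\sigma Y\|b\|_\sigma\ge2^r .
\end{equation}
In particular
\[
\Ht(b):=\prod_v\max(1,\|b\|_v)\prod_\sigma\max(1,Y\|b\|_\sigma)\ge2^r\qquad(b\ne0).
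\]

Fix an integral ideal $\mathfrak c$, of norm $|\mathfrak c|$, and consider the $b\in T$ that lie in $\mathfrak c^{-1}\cB_v$ for all $v$. Applying \eqref{eq:product} to their differences shows that the open balls of radius $|\mathfrak c|^{-1/r}\le1$ about the points $Yb$ are disjoint in $\prod_\sigma T_\sigma$, equipped with the maximum norm. Each ball has volume at least $C^{-r}|\mathfrak c|^{-3}$. The function $\prod_\sigma\max(1,\|\cdot\|_\sigma)^{-5}$ has integral at most $C^r$. On each ball it is at least $2^{-5r}$ times its value at the center. So its sum over the points $Yb$ is at most $C^r|\mathfrak c|^3$.

For a given $b$, the ideal $\mathfrak c$ of least norm with the above property has $|\mathfrak c|=\prod_v\max(1,\|b\|_v)$. Grouping the $b$ accordingly and using $\zeta_F(2)\le2^r$, we obtain
\[
\sum_{b\in T}\Ht(b)^{-5}\le C^r\sum_{\mathfrak c}|\mathfrak c|^{-2}\le C_1^r
\]
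for an absolute constant $C_1\ge1$. Fix an integer $k\ge5+\log_2(2C_1)$. Since $\Ht(b)\ge2^r$ for $b\neq0$,
\begin{equation}\label{eq:heightsum}
\sum_{b\ne0}\Ht(b)^{-k}\le2^{-r}<1 .
\end{equation}

\emph{Step 2: Fourier analysis on $T(\A)/T$.} Choose a smooth probability density $w$ with compact support in the positive definite cone of $\operatorname{Sym}_c(\R)$, such that $|\widehat w(b)|\le\max(1,\|b\|)^{-k}$. A suitable dilate of any bump function will do, and the choice depends only on $c$.

Let $\mathsf m$ be the following product probability measure on $T(\A)$. Its factor at $\sigma$ is $w$ dilated by $Y$. Its factor at $v$ is the image under $Q$ of the uniform measure on $L_v$. If $n\ge8k$, then Lemma~\ref{lem:density} gives $|\widehat{\mathsf m}(b)|\le\Ht(b)^{-k}$ for $b\in T$.

These numbers are the Fourier coefficients of the image of $\mathsf m$ in the compact group $T(\A)/T$. By \eqref{eq:heightsum}, that image has a continuous, strictly positive density. So the compact support of $\mathsf m$ maps onto $T(\A)/T$. In particular it contains a point $t\in T$. This point is totally positive, lies in each $Q(L_v)$, and satisfies $|N(t)|_\sigma\le CY^c$ for all $\sigma$.
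\end{proof}

\subsection{The mean value formula}

Fix $t$ as in Lemma~\ref{lem:small}, and put $\mathcal P_t=\{P_x:x\in L,\ Q(x)=t\}$.

\begin{proposition}\label{prop:sparse}
The family $\mathcal P_t$ is nonempty and locally finite. The union of its tubes has density at most
\[
\bigl(C^nn^{-n/2}\bigr)^r\,\mathsf d_F^{-1/2}\prod_{v\in\Sigma,\ v\nmid2}q_v^{-1/2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Real places.} Let $o\in\X$ be the standard base point. Let $\Omega_\sigma\subset V_\sigma$ be the set of $x$ with $Q(x)$ positive definite, where at $\sigma_1$ we also require $\dist(o,P_x)\le\frac12$. This set is invariant under $x\mapsto xg$ for $g\in\GL_c(\R)$. That map multiplies $dx$ by $|\det g|^n$ and $dt$ by $|\det g|^{c+1}$. Hence, for positive definite $u$,
\[
\theta_u(\Omega_\sigma)=(\det u)^{(n-c-1)/2}\,\theta_1(\Omega_\sigma).
\]
Integrating over the matrices $u$ with $\frac12\le u\le1$ gives
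\[
\theta_1(\Omega_\sigma)\le C^n\Vol\{x\in\Omega_\sigma:Q(x)\le1\}.
\]
Every component $x_i$ of such an $x$ has Euclidean length less than $2$. This is clear for $\sigma\ne\sigma_1$. At $\sigma_1$, a translation of length at most $\frac12$ moves $x_i$ into $o^\perp$, where the form is Euclidean, and its inverse has operator norm at most $e^{1/2}$. A ball of radius $2$ in $\R^n$ has volume at most $C^nn^{-n/2}$. Therefore
\begin{equation}\label{eq:real}
\theta_t(\Omega_\sigma)\le C^nn^{-n/2}\,|N(t)|_\sigma^{(n-c-1)/2}.
\end{equation}
The same argument shows that $X_t(F_\sigma)\cap\Omega_\sigma$ is compact, so $\mathcal P_t$ is locally finite.

\emph{Step 2: Siegel's formula.} We claim that, for measurable $\Phi\ge0$ on $X_t(\A)$,
\begin{equation}\label{eq:siegel}
\int_{G(F)\backslash G(\A)}\ \sum_{x\in X_t(F)}\Phi(g^{-1}x)\,dg=\int_{X_t(\A)}\Phi\,d\theta_t ,
\end{equation}
where $dg$ is the invariant probability measure. This is Siegel's formula as interpreted by Weil \cite{Weil}. We recall the derivation, which uses standard facts from \cite[Chapters 5 and 6]{PR}.

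The form $h\perp\langle-t\rangle$ is isotropic at every place. It is thus isotropic over $F$, by the Hasse--Minkowski theorem in types I and Q, and by its analogue for skew-hermitian forms of rank at least $3$ in type II \cite[Chapter 10, \S4]{Sch}. As $h$ is anisotropic, there is a point $x_0\in X_t(F)$. By Witt's theorem $X_t=G/G_0$, where $G_0$ is the simply connected group attached to $(x_0D)^\perp$.

The group $G(F_v)$ is transitive on $X_t(F_v)$ because $H^1(F_v,G_0)=1$. The group $G(F_\sigma)$ is transitive on $X_t(F_\sigma)$ because this manifold is connected. Together with Lang's theorem, this shows that $G(\A)$ is transitive on $X_t(\A)$. By the Hasse principle for $G_0$, the group $G(F)$ is transitive on $X_t(F)$. Finally, $\theta_t$ is the Tamagawa measure of $X_t$, and both $G$ and $G_0$ have Tamagawa number $1$. Unfolding the left side now gives \eqref{eq:siegel}.

\emph{Step 3: Conclusion.} Let $\Phi$ be the indicator function of $\prod_\sigma\Omega_\sigma\times\prod_vL_v$. By strong approximation, the left side of \eqref{eq:siegel} is the average of
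\[
z\longmapsto\#\{x\in L:Q(x)=t,\ \dist(z,P_x)\le\tfrac12\}
\]
over the quotient of $\X$ by the stabilizer of $L$ in $G(F)$. This average bounds the density of the tubes from above. The right side of \eqref{eq:siegel} is
\begin{equation}\label{eq:euler}
\prod_\sigma\theta_t(\Omega_\sigma)\prod_v\theta_t(L_v).
\end{equation}
It is positive because $t\in Q(L_v)$ for all $v$, so $\mathcal P_t\ne\varnothing$. Now insert \eqref{eq:real} and Lemma~\ref{lem:density}. By Lemma~\ref{lem:small}, the powers of $|N(t)|_\sigma$ and $\nu_v$ together contribute at most $C^{nr}$. It remains to use $\prod_v\omega_v=\mathsf d_F^{-1/2}$ and $\zeta_F(2)\le2^r$.
\end{proof}

\section{The Upper Bound for Arbitrary Arithmetic Lattices}\label{sec:upper}

The family $\mathcal P_t$ is invariant under the isometries of $L$, but $\Gamma$ may contain other similitudes. We first treat the auxiliary group
\[
\Gamma^*=\{\gamma\in\bar G(F):\ \gamma\in K_v\text{ for }v\in\Sigma,\ \ \gamma L_v\text{ is homothetic to }L_v\text{ for good }v\},
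\]
and then transfer its eigenfunctions to $\Gamma$.

\subsection{Counting multipliers}

\begin{lemma}\label{lem:selmer}
At most $5^r\mathsf d_F^{1/2}$ classes in $F^\times/F^{\times2}$ have even valuation at every finite place.
\end{lemma}

\begin{proof}
Put $Z=\mathsf d_F^{1/r}$. Suppose that $a\cO_F=\mathfrak a^2$. By Minkowski's theorem there is $0\ne z\in\mathfrak a^{-1}$ with $|z|_\sigma\le(Z/|a|_\sigma)^{1/2}$ for all $\sigma$. So the class of $a$ contains an algebraic integer $az^2$ in the box $[-Z,Z]^r$. To count such integers, let
\[
f(x)=\prod_\sigma\left(\frac{\sin(\pi x_\sigma/2Z)}{\pi x_\sigma/2Z}\right)^2,
\]
where $\pi$ now has its usual meaning. We have $f\ge(4/\pi^2)^r$ on the box, $\widehat f(0)=(2Z)^r$, and $\widehat f$ is supported in $[-1/(2Z),1/(2Z)]^r$. A nonzero element of the inverse different has norm at least $Z^{-r}$ in absolute value, so it lies outside this support. Poisson summation gives $\sum_{x\in\cO_F}f(x)=2^r\mathsf d_F^{1/2}$. The box therefore contains at most $(\pi^2/2)^r\mathsf d_F^{1/2}$ integers.
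\end{proof}

\begin{proposition}\label{prop:star}
The group $\Gamma^*$ is a lattice containing the image of a congruence subgroup of $\mathrm U(h)(F)$, and $\lambda_1(\Gamma^*)\le\lambda_*+Ce^{-n/C}$.
\end{proposition}

\begin{proof}
Since the $K_v$ are open, $\Gamma^*$ contains the image of a congruence subgroup. Let $\Gamma^*_1$ be the kernel of $\mu$ on $\Gamma^*$. Its elements are represented by isometries. These fix the homothety class of each $L_v$, and hence fix $L$. In particular $\Gamma_1^*$ is a lattice and preserves $\mathcal P_t$.

If a similitude maps $L_v$ to $aL_v$, then its multiplier has the same valuation as $a^2$, as one sees by comparing determinants. So the multipliers of elements of $\Gamma^*$ have even valuation outside $\Sigma$. By Lemma~\ref{lem:selmer},
\[
[\Gamma^*:\Gamma_1^*]\le2^{|\Sigma|}\,5^r\,\mathsf d_F^{1/2}.
\]
The family $\Gamma^*\mathcal P_t$ is a union of at most this many translates of $\mathcal P_t$. Multiply the index by the bound of Proposition~\ref{prop:sparse}. The discriminants cancel. Moreover $2q_v^{-1/2}<1$ unless $v$ divides $6$, and at most $2r$ places divide $6$. So the tubes of $\Gamma^*\mathcal P_t$ have density at most $(20\,C^nn^{-n/2})^r$. For large $n$ this is less than $e^{-n}$, whatever the value of $r$. Now apply Lemma~\ref{lem:tube}.
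\end{proof}

\subsection{Transfer of eigenfunctions}

At a good place Lemma~\ref{lem:density} provides no gain. We therefore cannot afford to enlarge the family of subspaces to account for elements of $\Gamma$ whose multiplier has odd valuation there. Instead we average eigenfunctions, and show that the average cannot vanish.

\begin{proposition}\label{prop:transfer}
Every eigenvalue of $\Gamma^*\backslash\X$ is an eigenvalue of $\Gamma\backslash\X$.
\end{proposition}

\begin{proof}
Fix $\lambda>0$. Let $\mathcal E$ be the space of $\lambda$-eigenfunctions on $\X$ that are invariant under $G(F)\cap U$ for some compact open $U<G(\A_f)$. Since $G(F)$ is dense in $G(\A_f)$, its action on $\mathcal E$ extends to a smooth action of $G(\A_f)$.

\emph{Step 1: Two hyperspecial subgroups have no common fixed vector.} Let $v$ be good, and let $U_v$ be the stabilizer of $L_v$ in $G(F_v)$. It is hyperspecial. As $G$ is simply connected, it is a maximal proper subgroup of $G(F_v)$ \cite{Tits}. It acts irreducibly on $\cM/\pi\cM$, so the only lattices in $W$ that it preserves are homothetic to $\cM$. Hence, if $\gamma\in\bar G(F_v)$ has a multiplier of odd valuation, then $\gamma U_v\gamma^{-1}\ne U_v$, and the two groups generate $G(F_v)$.

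A vector of $\mathcal E$ fixed by both groups is thus fixed by $G(F)\cap G(F_v)U$ for some compact open $U$. By strong approximation with respect to $v$, this subgroup is dense in $G(F_{\sigma_1})$. So the vector is a constant function, and it vanishes because $\lambda>0$.

\emph{Step 2: Averaging.} For $\gamma\in\Gamma$ and good $v$, let $e_v(\gamma)\in\Z/2\Z$ be the parity of the valuation of $\mu(\gamma)$. The homomorphism $e=(e_v)_v$ has finite image because $\Gamma$ is finitely generated. By the choice of the $L_v$, its kernel lies in $\Gamma^*$. For the same reason, the group $\gamma U_v\gamma^{-1}$ depends only on $e_v(\gamma)$.

Let $\phi\ne0$ be a $\Gamma^*$-invariant $\lambda$-eigenfunction. Then $\phi\in\mathcal E$, and $\phi$ is fixed by $U_v$ for every good $v$. For $a=e(\gamma)$, the nonzero function $\phi_a=\phi\circ\gamma^{-1}$ depends only on $a$, and it is fixed by $\gamma U_v\gamma^{-1}$. The sum $\sum_{a\in e(\Gamma)}\phi_a$ is $\Gamma$-invariant, so it suffices to show that it is nonzero.

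Suppose that it is zero, and choose a minimal nonempty set $I\subset e(\Gamma)$ with $\sum_{a\in I}\phi_a=0$. Then $|I|\ge2$, so there is a place $v$ at which both parities occur in $I$. We have
\[
\sum_{a\in I,\ a_v=0}\phi_a=-\sum_{a\in I,\ a_v=1}\phi_a .
\]
This vector is fixed by both of the groups in Step 1, so it is zero. This contradicts the minimality of $I$.
\end{proof}

\section{Odd Dimensions: Towers with a Large Gap}\label{sec:odd}

In this section $F=\Q$. For a group $H$ over $\Q$ we write $[H]=H(\Q)\backslash H(\A)$, with its probability measure.

\subsection{Dimension five}

Let $A$ be the central division algebra of degree $4$ over $\Q$ with invariants $\frac14$ at $2$ and at $3$, $\frac12$ at $\infty$, and $0$ elsewhere. Put $H=\SL_1(A)$. Then $[H]$ is compact, $H(\R)=\SL_2(\mathbf H)=\operatorname{Spin}(5,1)$, and $H(\Q_2)$ is \emph{compact}.

We use three results on automorphic forms.
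\begin{enumerate}
\item[\textbf{(A)}] \emph{The Jacquet--Langlands correspondence} \cite{BR}. For every irreducible $\Pi'$ in $L^2(A^\times\R_{>0}\backslash A^\times_\A)$ there is a discrete automorphic representation $\Pi$ of $\GL_4(\A)$ with $\mathrm{LJ}(\Pi_p)=\pm\Pi'_p$ for all $p\le\infty$. The map $\mathrm{LJ}$ is a homomorphism of Grothendieck groups. Consider a standard module, induced from an essentially square-integrable representation of a Levi subgroup. If the Levi subgroup does not transfer to $A_p^\times$, the module is sent to $0$. Otherwise it is sent, up to sign, to the module induced from the corresponding essentially square-integrable representation. Characters are sent to characters, up to sign.
\item[\textbf{(B)}] \emph{The residual spectrum} \cite{MW}. Such a $\Pi$ is a character, or is cuspidal, or is a quotient of $\tau|\det|^{1/2}\times\tau|\det|^{-1/2}$ for a unitary cuspidal representation $\tau$ of $\GL_2(\A)$.
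\item[\textbf{(C)}] \emph{The Kim--Sarnak bound} \cite[Theorem 1]{BB}. If $\Pi$ is cuspidal, then $\Pi_\infty$ is a full induced representation $\delta_1|\det|^{s_1}\times\dots\times\delta_j|\det|^{s_j}$. Here the $\delta_i$ are unitary and square-integrable modulo the center, and the $s_i$ are real with $|s_i|\le\frac9{22}$.
\end{enumerate}

\begin{proposition}\label{prop:five}
If $U<H(\A_f)$ is a compact open subgroup containing $H(\Q_2)$, then the first positive eigenvalue of $(H(\Q)\cap U)\backslash\HH^5$ is at least $4-(\frac9{11})^2=\frac{13}{11}(4-\frac{13}{11})$.
\end{proposition}

\begin{proof}
Let $\phi$ be an eigenfunction with eigenvalue $\lambda>0$. By strong approximation we may view it as a function on $[H]$. It is invariant under the compact group $K=\mathrm{Sp}(2)\times H(\Q_2)$.

The space $[H]$ is a closed subset of the compact space $Z=A^\times\R_{>0}\backslash A_\A^\times$. Extend $\phi$ continuously to $Z$, approximate the extension uniformly by automorphic forms, and average over $K$. This shows that some irreducible $\Pi'\subset L^2(Z)$ contains a smooth $K$-fixed vector whose restriction to $[H]$ is not orthogonal to $\phi$. Hence $\Pi'_\infty$ is spherical with Laplace eigenvalue $\lambda$. Also $\Pi'_2$ has a vector fixed by the normal subgroup $H(\Q_2)$, so $\Pi_2'=\chi\circ\nrd$ for a unitary character $\chi$. Let $\Pi$ be given by (A). It is not a character, since $\lambda>0$.

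No proper Levi subgroup transfers to $A_2^\times$, and $\chi\circ\nrd$ corresponds to the Steinberg representation twisted by $\chi$. This representation must therefore occur in the expansion of $\Pi_2$ in standard modules. So the cuspidal support of $\Pi_2$ has exponents $\pm\frac12,\pm\frac32$. The cuspidal support of an irreducible unitary representation of $\GL_2(\Q_2)$ has exponents in $[-\frac12,\frac12]$. In the third case of (B) the exponents of $\Pi_2$ would thus lie in $[-1,1]$. We conclude that $\Pi$ is cuspidal.

Since $\mathrm{LJ}(\Pi_\infty)\ne0$, the inducing Levi subgroup in (C) is $\GL_2\times\GL_2$. Therefore $\Pi'_\infty=\delta_1'\nrd^{s_1}\times\delta_2'\nrd^{s_2}$, with $\delta_i'$ irreducible unitary representations of $\mathbf H^\times$. As $\Pi'_\infty$ is spherical, the $\delta_i'$ are characters. So $\Pi_\infty'$ is a spherical principal series. The square root of the modulus character corresponds to $(s_1,s_2)=(1,-1)$, so $\lambda=4-\zeta^2$ with $\operatorname{Re}\zeta=s_1-s_2$. Hence $\lambda\ge4-(\frac9{11})^2$.
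\end{proof}

\subsection{Restriction with fixed level at one prime}

By the exceptional isomorphism $A_3=D_3$ \cite[\S\S15.D and 26]{KMRT}, the group $H$ is the spin group of an algebra of degree $6$ with orthogonal involution, and this algebra is Brauer equivalent to $A\otimes A$. In other words, $H$ is the simply connected group of a skew-hermitian form $h_0$ of rank $3$ over the indefinite quaternion algebra $D$ of discriminant $6$. For a suitable sign in \eqref{eq:morita}, the real signature of $h_0$ is $(5,1)$.

Let $d\ge5$ be odd. Add to $h_0$ a positive definite skew-hermitian form of rank $(d-5)/2$. We obtain a space $(V,h)$ of type II, and an inclusion $H\subset G$. The form $h$ is anisotropic, since an isotropic vector would give a totally isotropic plane in $\R^{d,1}$.

Since $H(\Q_2)$ is compact, there is a $\Z$-lattice $L\subset V$ such that $L\otimes\Z_2$ is stable under $H(\Q_2)$. For $j\ge1$, let $\Gamma_j<\mathrm U(h)^\circ(\Q)$ be the principal congruence subgroup of level $5^j$ with respect to $L$, and put $M_j=\Gamma_j\backslash\HH^d$. The $\Gamma_j$ are torsion-free, are normal in $\Gamma_1$, and have trivial intersection. So the $M_j$ form a tower of closed manifolds whose injectivity radius tends to infinity.

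\begin{proposition}\label{prop:restriction}
For every $j$ we have $\lambda_1(M_j)\ge\frac{13}{11}\left(d-1-\frac{13}{11}\right)>d-2$.
\end{proposition}

\begin{proof}
Let $\phi$ be a real eigenfunction on $M_j$ with eigenvalue $a(d-1-a)$, where $0<a<(d-1)/2$. We must show that $a\ge\frac{13}{11}$. View $\phi$ as a function of norm $1$ on $[G]$. It is invariant under the stabilizer $K_\infty$ of a point $o\in\HH^5\subset\HH^d$. It is also invariant under a compact open subgroup $U=\prod_pU_p$ with $U_2\supset H(\Q_2)$.

Let $(a_\rho)\subset H(\R)$ be the group of translations along a geodesic through $o$, parametrized by distance. Put $\Psi_\rho(z)=\phi(za_\rho)\phi(z)$. Then $\varphi(\rho)=\int_{[G]}\Psi_\rho$ is the spherical function of $\HH^d$ with the given eigenvalue. In particular, $e^{a\rho}\varphi(\rho)$ has a finite positive limit as $\rho\to\infty$.

\emph{Step 1: Decay on translates of $[H]$.} For $g\in G(\Q_7)$, consider the function $x\mapsto\phi(xg)$ on $[H]$. It is invariant under $K_\infty\cap H(\R)$, and under a compact open subgroup of $H(\A_f)$ that still contains $H(\Q_2)$. Expand it in Laplace eigenfunctions. By Proposition~\ref{prop:five}, the spherical functions of its nonconstant components are bounded in absolute value by $Ce^{-13\rho/11}$. The constant component contributes a term independent of $\rho$. So for $\rho'\ge\rho\ge0$,
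\begin{equation}\label{eq:translate}
\left|\int_{[H]}(\Psi_\rho-\Psi_{\rho'})(xg)\,dx\right|\le Ce^{-13\rho/11}\int_{[H]}\Psi_0(xg)\,dx .
\end{equation}

\emph{Step 2: Equidistribution.} Let $g_i\to\infty$ in $G(\Q_7)$. For a continuous function $\Psi$ on $[G]/U$, put
\[
T_i\Psi(z)=\int_{U_7}\Psi(zug_i)\,du,
\]
where $du$ is the probability Haar measure. The group $G(\Q_7)$ acts ergodically on $[G]$, by strong approximation. By the Howe--Moore theorem, $T_i\Psi\to\int_{[G]}\Psi$ weakly in $L^2([G]/U)$. The $T_i$ are contractions in the uniform norm and commute with $G(\R)$, whose orbit maps into $[G]/U$ are open. So the functions $T_i\Psi$ are equicontinuous, and the convergence is uniform.

\emph{Step 3: Conclusion.} Take $g=ug_i$ in \eqref{eq:translate}, average over $u$, and let $i\to\infty$. This gives $|\varphi(\rho)-\varphi(\rho')|\le Ce^{-13\rho/11}$. Letting $\rho'\to\infty$ gives $\varphi(\rho)\le Ce^{-13\rho/11}$, and hence $a\ge\frac{13}{11}$.
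\end{proof}

\begin{remark}[The case $d=5$]
For $d=5$ the towers satisfy $\lambda_1\ge403/121>3.33$. If the Ramanujan conjecture holds for $\GL_4$ at the real place, the proof of Proposition~\ref{prop:five} gives $\lambda_1\ge4=(d-1)^2/4$.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:proof}

The last ingredient is the following consequence of \cite{BC}.

\begin{theorem}[Bergeron--Clozel]\label{thm:BC}
Let $M$ be the quotient of $\HH^d$ by a torsion-free congruence subgroup of $\mathrm U(h)^\circ(F)$, for data of type I or II. Every eigenvalue of $M$ smaller than $\frac{(d-1)^2}4-\frac14$ has the form $j(d-1-j)$, where $j$ is an integer and $0\le j<\frac{d-1}2$.
\end{theorem}

In particular, if $d\ge7$, the only possible eigenvalues of such an $M$ in the interval $(0,2d-6+\frac12)$ are $d-2$ and $2d-6$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Unavoidable eigenvalues.} Let $\Gamma$ be an arithmetic lattice in $\operatorname{Isom}(\HH^d)$. If $d$ exceeds an absolute constant, Proposition~\ref{prop:star} gives $\lambda_1(\Gamma^*)<\lambda_*+\frac12$. The orbifold $\Gamma^*\backslash\HH^d$ is covered by a manifold as in Theorem~\ref{thm:BC}. Hence $\lambda_1(\Gamma^*)=d-2$ in type I, and $\lambda_1(\Gamma^*)\in\{d-2,2d-6\}$ in type II. By Proposition~\ref{prop:transfer}, this number is an eigenvalue of $\Gamma\backslash\HH^d$.

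\smallskip\noindent
\textbf{Large gaps.} Let $d\ge7$ be odd. By Proposition~\ref{prop:restriction}, the congruence manifolds $M_j$ have $\lambda_1(M_j)>d-2$. Theorem~\ref{thm:BC} then gives $\lambda_1(M_j)\ge2d-6$.

\smallskip\noindent
\textbf{The maximum.} Let $d\ge d_0$. Part (1) gives $\lambda_1\le\Lambda_d$ for all closed arithmetic manifolds. For odd $d$, equality holds for every $M_j$. For even $d$, Theorem~\ref{thm:BC} shows that equality holds for every closed congruence manifold, and these have arbitrarily large injectivity radius.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inverse}]
The first assertion is immediate from Theorem~\ref{thm:main}. Suppose that $d$ is even and $\lambda_k^*>d-2$. Every sufficiently good approximating manifold has $\lambda_i=d-2$ for some $i<k$. One index $i$ occurs infinitely often along an approximating sequence, and then $\lambda_i^*=d-2$.
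\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quat}]
For $m\ge2$ every lattice in $\operatorname{Isom}(\HH^m_{\mathbf H})$ is arithmetic \cite{Cor,GS}, and so is of type Q. Apply Propositions~\ref{prop:star} and~\ref{prop:transfer}, with $\lambda_*=16m-8$.
\end{proof}

\begin{remark}[Dependence on the endoscopic classification]
Theorem~\ref{thm:BC} rests on Arthur's classification \cite{Art}; for the inputs left pending there, see \cite{AGI,HD}. Nothing else in this paper uses that classification. In particular, Theorem~\ref{thm:quat}, Proposition~\ref{prop:restriction}, and the bound $\lambda_1\le\Lambda_d+Ce^{-d/C}$ for arithmetic manifolds of large dimension are independent of it.
\end{remark}

\section{A Concrete Example: The Field \texorpdfstring{$\Q(\sqrt5)$}{Q(sqrt 5)}}\label{sec:example}

Let $F=\Q(\sqrt5)$, $L=\cO_F^{\,d+1}$, and
\[
Q=-\tfrac{1+\sqrt5}2\,x_0^2+x_1^2+\dots+x_d^2 .
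\]
Let $\Gamma$ be the image in $\operatorname{Isom}(\HH^d)$ of the orthogonal group of $L$. We show that $\lambda_1(\Gamma)=d-2$ for every $d\ge15$.

Take $t=1$. The lattice $L$ is unimodular, so $|\mathfrak g_v(b)|\le\max(1,\|b\|_v)^{-n/2}$. Since $\dim T=1$, the proof of \eqref{eq:local} applies as soon as $n\ge6$. The lattice $\cB_v$ is half the inverse different, so $\prod_v\nu_v=20$ and
\[
\prod_v\theta_1(L_v)\le\zeta_F(2)\,5^{-1/2}\,20^{1-n/2}.
\]
Write $|S^j|$ for the volume of the unit $j$-sphere. The two real places contribute
\[
2^{n/2-1}|S^d|\qquad\text{and}\qquad 2^{n/2-1}|S^{d-1}|\int_{-1/2}^{1/2}\cosh^{d-1}\rho\,d\rho .
\]
We have $\zeta_F(2)<3$, and $|S^j|<6$ for $j\ge14$. By \eqref{eq:euler}, the density of the tubes is at most
\[
\zeta_F(2)\,5^{-d/2}\,|S^d|\,|S^{d-1}|\cosh^{d-1}(\tfrac12)\le108\cdot(0.51)^d<0.01 .
\]

Now take $\chi=\cos\pi\rho$ in \eqref{eq:groundstate}. The weight there is decreasing, so $\lambda_{\mathrm{tube}}\le d-2+\pi^2$. Lemma~\ref{lem:tube} gives
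\[
\lambda_1(\Gamma)\le\frac{d-2+\pi^2}{0.99}<2d-6\qquad(d\ge15),
\]
and Theorem~\ref{thm:BC} forces $\lambda_1(\Gamma)=d-2$. For $d=15$, every closed manifold covering this orbifold therefore has the eigenvalue $13$, while the spectrum of $\HH^{15}$ starts at $49$.

\end{document}
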